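# Entangled linear orders and Monk's incomparability problem in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that for every infinite cardinal $\theta$ there is a proper class of cardinals $\mu=\mu^\theta$ for which there is a $\theta^+$-entangled linear order of cardinality $\mu^+$. This answers a question of Shelah. It also solves a problem of Monk: there is a Boolean algebra $B$ with $\operatorname{inc}(B^\theta/D)>|\operatorname{inc}(B)^\theta/D|$ for every nonprincipal ultrafilter $D$ on $\theta$. A second construction shows that the open graph axiom and Baumgartner's isomorphism principle fail for the generalized Baire space at every uncountable $\kappa=\kappa^{<\kappa}$. It also gives, from CH alone, an $\aleph_1$-entangled order of size $\aleph_2$.

## 1. Introduction

A linear order $I$ of cardinality $\lambda$ is *$\kappa$-entangled* if the following holds. Whenever $\rho<\kappa$, $u\subseteq\rho$, and $t_\iota^\varepsilon\in I$ ($\iota<\lambda$, $\varepsilon<\rho$) are pairwise distinct, there are $\iota<\iota'$ such that
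$$t^\varepsilon_\iota<t^\varepsilon_{\iota'}\iff \varepsilon\in u\qquad(\varepsilon<\rho).$$
*Entangled* means $\aleph_0$-entangled. For a Boolean algebra $B$, $\operatorname{inc}(B)$ is the supremum of the sizes of its sets of pairwise incomparable elements. The two notions are linked as follows.

**Fact 1.1** (see [Sh462, §1] or [M1, p. 225]). If $I$ is entangled and $|I|$ is regular and uncountable, then the interval algebra of $I$ has no set of $|I|$ pairwise incomparable elements.

Monk asked whether incomparability can jump in an ultraproduct, that is, whether ZFC gives an example of
$$\operatorname{inc}\Big(\prod_i B_i/D\Big)>\Big|\prod_i\operatorname{inc}(B_i)/D\Big|.$$
This is Problem 59 of [M1], listed as open in [M2], and it is a main concern of [Sh462]. There Shelah reduced it to the following question, which he posed again in [Sh652, Question 0.9] and [Sh666, Question 5.12].

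> Is there an entangled linear order of cardinality $\mu^+$ with $\mu=\mu^{\aleph_0}$? Given $\theta$, is there a class of such $\mu$ with $\mu=\mu^\theta$?

### Previous results

Bonnet and Shelah [BS] and Todorčević [T1] constructed entangled orders of size $\operatorname{cf}(2^{\aleph_0})$. Shelah [Sh462] proved that for every $\kappa$ there are $\kappa$-entangled orders in a proper class of successor cardinals $\mu^+$, but without securing $\mu^{\aleph_0}=\mu$. A positive answer to the question was known from instances of GCH, and also from very strong failures of GCH, such as $2^\nu\ge\aleph_{\nu^{+4}}$ with $\nu=\nu^\theta$. The intermediate cardinal arithmetic remained open [Sh462, Sh666].

The analogues of Monk's problem for length, spread, hereditary density and hereditary Lindelöf degree were solved by Shelah (see [M2]). The reverse inequality for incomparability is consistent [ShSp].

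For regular $\kappa$, Shafir and Shelah [SaSh, 2.13] obtained a $\kappa$-entangled order of size $\kappa^+$ from $\kappa=\kappa^{<\kappa}>\beth_\omega$ and $2^\kappa=\kappa^+$. For $\kappa=\nu^+=2^\nu$, a $\nu$-entangled order of size $\kappa^+$ is added by forcing in [Sh462, §2]. Inamdar and Rinot [IR] construct entangled *sequences* of higher Aronszajn lines, assuming that special Aronszajn trees exist.

### New results

**Theorem A.** Let $\mu$ be singular, with $\kappa=\operatorname{cf}\mu>\aleph_0$. Suppose that $\mu<\aleph_\mu$ and that $\nu^\kappa<\mu$ for all $\nu<\mu$. Then there is a $\kappa$-entangled linear order of cardinality $\mu^+$.

Nothing is assumed about $2^\mu$ or $\operatorname{pp}(\mu)$. For example, the theorem applies to $\aleph_{\omega_1}$ whenever this is a strong limit cardinal. ZFC proves that there are many cardinals satisfying the hypotheses, and this settles both problems.

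**Theorem B.** For every infinite cardinal $\theta$ there is a proper class of cardinals $\mu=\mu^\theta$ such that:

1. there is a $\theta^+$-entangled linear order of cardinality $\mu^+$;
2. there is an interval algebra $B$ such that, for every nonprincipal ultrafilter $D$ on $\theta$,
$$|\operatorname{inc}(B)^\theta/D|\le\mu<\mu^+=\operatorname{inc}(B^\theta/D).$$

Give ${}^\kappa\kappa$ the bounded topology. The axiom $\mathrm{OGA}_\kappa$ says that every open graph on a subset of ${}^\kappa\kappa$ is either $\kappa$-colourable or has a complete subgraph of size $\kappa^+$. For $\kappa=\aleph_0$ this is Todorčević's axiom [T2]. For uncountable $\kappa$, its restriction to definable sets is consistent [ScSz].

**Theorem C.** Let $\kappa=\kappa^{<\kappa}$ be uncountable.

1. There are two suborders of $({}^\kappa2,<_{\rm lex})$ of size $\kappa^+$ which have no isomorphic suborders of size $\kappa^+$.
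2. $\mathrm{OGA}_\kappa$ is false.
3. If $\kappa$ is a successor cardinal, there is a $\kappa$-entangled linear order of cardinality $\kappa^+$. More generally, this holds if $\kappa$ carries no nonprincipal $\kappa$-complete $\kappa$-saturated ideal.

Part (1) shows that Baumgartner's theorem [Ba] has no analogue for ${}^\kappa2$. It says nothing about $\aleph_2$-dense sets of ordinary reals.

**Methods.** Reversing a lexicographic order at selected nodes is the method of [Sh462, §3]. The orders in Theorem C(1) are higher versions of the increasing sets of Abraham and Shelah [AS]. The infinite chain of codes in §3 is reminiscent of Devlin and Shelah [DS]. The sets in §4.2 come from Shelah's construction of partial squares [Sh351]. Lemma 4.6 was suggested by Silver's analysis of indecomposable ultrafilters [Si].

## 2. Synchronized families

Both constructions produce the same kind of object. Let $\mu$ be an infinite cardinal and $\kappa=\operatorname{cf}\mu$.

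A *matrix* is a family $\mathcal A$ of $\mu^+$ many functions $a:\rho\to\mu^+$ with pairwise disjoint ranges, where $0<\rho<\kappa$ is fixed. Its members are called *rows*. A row may have repetitions.

Let $L$ be a linear order, and let $x_\alpha\in{}^\mu L$ ($\alpha<\mu^+$) be distinct. Write $\Delta(x,y)$ for the first coordinate at which $x$ and $y$ differ. Let $\operatorname{Sp}(\mathcal A)$ be the set of $w<\mu$ for which there are distinct $a,b\in\mathcal A$ such that, for **every** $\varepsilon<\rho$,
$$\Delta(x_{a(\varepsilon)},x_{b(\varepsilon)})=w\quad\text{and}\quad x_{a(\varepsilon)}(w)<x_{b(\varepsilon)}(w).$$
Thus all entries of the two rows split at the same place and in the same direction.

**Definition 2.1.** $\operatorname{Syn}(\mu,\theta)$ asserts that there are such $L$ and $\langle x_\alpha:\alpha<\mu^+\rangle$, and a map $c:\mu\to\theta$, satisfying:

- the tree $T=\{x_\alpha\restriction w:\alpha<\mu^+,\ w<\mu\}$ has size at most $\mu$;
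- $c[\operatorname{Sp}(\mathcal A)]=\theta$ for every matrix $\mathcal A$.

**Lemma 2.2.** Assume $\mu^{<\kappa}=\mu$ and $\operatorname{Syn}(\mu,\mu)$.

1. There is a $\kappa$-entangled linear order of size $\mu^+$.
2. There is an interval algebra $B$ with $\operatorname{inc}(B)\le\mu$ such that $\operatorname{inc}(B^\theta/D)=\mu^+$ for every infinite $\theta<\kappa$ and every nonprincipal ultrafilter $D$ on $\theta$.

*Proof.* In the definition of entangledness it suffices to obtain $\iota\ne\iota'$, as in [Sh462]. To see this, apply the weaker property to the concatenated rows $t_{2\iota}{}^\frown t_{2\iota+1}$, prescribing $u$ on the first half and its complement on the second. If $\iota<\iota'$, use $2\iota<2\iota'$. Otherwise use $2\iota'+1<2\iota+1$.

(1) List $[T]^{<\kappa}$ as $\langle s_\zeta:\zeta<\mu\rangle$. For $\alpha\neq\beta$, put $w=\Delta(x_\alpha,x_\beta)$. Order $\alpha,\beta$ as $x_\alpha(w),x_\beta(w)$ are ordered, except that the comparison is reversed if $x_\alpha\restriction w$ extends a member of $s_{c(w)}$. This is a linear order, since at each node of $T$ we use either $L$ or its reverse.

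Let $t^\varepsilon_\iota$ and $u\subseteq\rho$ be given. Since $\rho<\operatorname{cf}\mu$ and $\mu^{<\kappa}=\mu$, we can pass to $\mu^+$ rows for which
$$x_{t_\iota^\varepsilon}\restriction w_*=r_\varepsilon,$$
where $w_*$ and the $r_\varepsilon$ do not depend on $\iota$, and the $r_\varepsilon$ are distinct. Choose $\zeta$ with $s_\zeta=\{r_\varepsilon:\varepsilon\notin u\}$. Two of these rows split simultaneously, in the same direction, at some $w$ of colour $\zeta$. Necessarily $w\ge w_*$. The comparison is therefore reversed exactly for $\varepsilon\notin u$.

(2) Now let $\langle s_\zeta:\zeta<\mu\rangle$ list the finite subsets of $\mu\times T$. For $j<\mu$ define an order $\prec_j$ on $\mu^+$ as before, reversing the comparison when some $(j,r)\in s_{c(w)}$ has $r\subseteq x_\alpha\restriction w$. Let $I$ be the ordered sum $\sum_{j<\mu}(\mu^+,\prec_j)$, with underlying set $\mu\times\mu^+$.

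We check that $I$ is entangled. Consider pairwise distinct points $(j^\varepsilon_\iota,\alpha^\varepsilon_\iota)$ for $\iota<\mu^+$ and $\varepsilon<n$, and let $u\subseteq n$. We may assume that $j^\varepsilon_\iota=j^\varepsilon$. Each ordinal then occurs in at most $n$ of the rows $\langle\alpha_\iota^\varepsilon:\varepsilon<n\rangle$, so we may assume that these rows form a matrix. We may also assume that $x_{\alpha^\varepsilon_\iota}\restriction w_*=r_\varepsilon$, where $w_*$ separates the distinct entries of each row. The pairs $(j^\varepsilon,r_\varepsilon)$ are distinct. Now argue as in (1), using $s_\zeta=\{(j^\varepsilon,r_\varepsilon):\varepsilon\notin u\}$.

Let $B$ be the interval algebra of $I$. By Fact 1.1, $\operatorname{inc}(B)\le\mu$. Put
$$b_\alpha=\big\langle\,[(2j,\alpha),(2j+1,\alpha)):j<\theta\,\big\rangle/D.$$
If $x_\alpha<_{\rm lex}x_\beta$, then $\alpha\prec_j\beta$ for all but finitely many $j$. Hence, for all but finitely many $j$,
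$$(2j,\alpha)<(2j,\beta)<(2j+1,\alpha)<(2j+1,\beta).$$
So the $b_\alpha$ are pairwise incomparable. Finally, $|B^\theta/D|\le(\mu^+)^\theta=\mu^+$. ∎

## 3. Regular cardinals

**Theorem 3.1.** If $\kappa=\kappa^{<\kappa}>\aleph_0$, then $\operatorname{Syn}(\kappa,1)$ holds.

*Proof.* For $\alpha<\kappa^+$ fix surjections $e_\alpha:\kappa\to\alpha+1$ and distinct $r_\alpha\in{}^\kappa2$. For $s\in{}^{<\omega}\kappa$ define $\alpha^s$ by
$$\alpha^\varnothing=\alpha,\qquad \alpha^{s^\frown\langle\zeta\rangle}=e_{\alpha^s}(\zeta).$$
For $\xi<\kappa$ let $M_{\alpha,\xi}=\{\alpha^s:s\in{}^{<\omega}\xi\}$. This set has size less than $\kappa$ and maximum $\alpha$.

Write $\alpha\equiv_\xi\beta$ if, for all $s,t\in{}^{<\omega}\xi$,
$$\alpha^s<\alpha^t\iff\beta^s<\beta^t,\qquad\text{and}\qquad r_{\alpha^s}\restriction\xi=r_{\beta^s}\restriction\xi.$$
Each $\equiv_\xi$ has at most $2^{|\xi|+\aleph_0}\le\kappa$ classes. The relation $\equiv_0$ has one class. The relations decrease continuously, and their intersection is equality. If $\alpha\equiv_\xi\beta$, then $\alpha^s\mapsto\beta^s$ is the order isomorphism from $M_{\alpha,\xi}$ onto $M_{\beta,\xi}$, and
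$$\alpha^s\equiv_\xi\beta^s\qquad(s\in{}^{<\omega}\xi).\tag{1}$$

Choose $v_\xi:\kappa^+\to\kappa$ whose nonempty fibres are the $\equiv_{\xi+1}$-classes. Let $L={}^{<\kappa}\kappa$, ordered lexicographically, with proper initial segments coming first. Define
$$x_\alpha(\xi)=\langle v_\xi(\gamma):\gamma\in M_{\alpha,\xi}\rangle\in L,$$
where $M_{\alpha,\xi}$ is listed in increasing order. The associated tree has size at most $\kappa$.

We have $x_\alpha(\xi)=x_\beta(\xi)$ if and only if $\alpha\equiv_{\xi+1}\beta$. For one direction look at the last entry, and for the other use (1) at $\xi+1$. Thus the $x_\alpha$ are distinct, and $\Delta(x_\alpha,x_\beta)$ is the largest $\xi$ with $\alpha\equiv_\xi\beta$.

For $\alpha\ne\beta$ let $\xi=\Delta(x_\alpha,x_\beta)$, and let $\varphi:M_{\alpha,\xi}\to M_{\beta,\xi}$ be the order isomorphism. Let $\gamma\in M_{\alpha,\xi}$ be least with $v_\xi(\gamma)\ne v_\xi(\varphi(\gamma))$. These two values decide whether $x_\alpha(\xi)<x_\beta(\xi)$. Put $p(\alpha,\beta)=(\xi,\gamma)$, and well-order such pairs lexicographically.

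**Claim.** Suppose that $\alpha\equiv_\eta\beta$, that $\zeta<\eta$, and that $\alpha'=e_\alpha(\zeta)$ differs from $\beta'=e_\beta(\zeta)$. Then $p(\alpha,\beta)\le p(\alpha',\beta')$. If equality holds, the two pairs split at the same coordinate and in the same direction.

Indeed, $\xi=\Delta(x_\alpha,x_\beta)\ge\eta$, so (1) gives $\Delta(x_{\alpha'},x_{\beta'})\ge\xi$. Suppose these two coordinates are equal. Then $M_{\alpha',\xi}\subseteq M_{\alpha,\xi}$, and the isomorphism for $(\alpha',\beta')$ is a restriction of $\varphi$. So the least point of disagreement for $(\alpha,\beta)$ is at most that for $(\alpha',\beta')$. If these points coincide, the same two values decide both comparisons. This proves the claim.

Let $\mathcal A$ be a matrix with rows of length $\rho$. Choose distinct rows $a^\iota_n\in\mathcal A$, for $\iota<\kappa^+$ and $n<\omega$, so that every entry of $a^\iota_n$ is below every entry of $a^\iota_{n+1}$. Choose $\zeta^\iota(n,\varepsilon,\varepsilon')<\kappa$ with
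$$e_{a^\iota_{n+1}(\varepsilon)}\big(\zeta^\iota(n,\varepsilon,\varepsilon')\big)=a^\iota_n(\varepsilon').$$
As $\kappa$ is regular and uncountable, all values of $\zeta^\iota$ lie below some $\eta^\iota<\kappa$. As $\kappa^{<\kappa}=\kappa$, there are $\iota\ne\iota'$ such that $\zeta^\iota=\zeta^{\iota'}$, $\eta^\iota=\eta^{\iota'}=\eta$, and
$$a^\iota_n(\varepsilon)\equiv_\eta a^{\iota'}_n(\varepsilon)\qquad(n<\omega,\ \varepsilon<\rho).$$

Put $p_n(\varepsilon)=p(a^\iota_n(\varepsilon),a^{\iota'}_n(\varepsilon))$. By the claim, $p_{n+1}(\varepsilon)\le p_n(\varepsilon')$ for all $n,\varepsilon,\varepsilon'$. Choose $n$ and $\varepsilon'$ to minimize $p_n(\varepsilon')$. Then $p_{n+1}(\varepsilon)=p_n(\varepsilon')$ for every $\varepsilon$. By the claim again, all entries of $a^\iota_{n+1}$ and $a^{\iota'}_{n+1}$ split at the same coordinate and in the same direction. Hence $\operatorname{Sp}(\mathcal A)\ne\varnothing$. ∎

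**Proof of Theorem C.** Let $X=\{x_\alpha:\alpha<\kappa^+\}$ be the family just constructed, ordered lexicographically. There is no strictly decreasing partial function on $X$ of size $\kappa^+$ with values in $X$. Otherwise its graph could be thinned to give a matrix $\mathcal A$ with $\operatorname{Sp}(\mathcal A)=\varnothing$.

(1) List $T$ as $\{t_\xi:\xi<\kappa\}$. Map $x\in X$ to the element of ${}^\kappa2$ whose $\xi$-th value is $1$ exactly when $x\restriction\operatorname{dom}(t_\xi)>_{\rm lex}t_\xi$. This map is injective and coordinatewise monotone, so it is an order embedding. Interchanging $0$ and $1$ embeds the reverse of $X$. The two images are as required.

(2) Since $|L|=\kappa$, we may regard $X^2$ as a subspace of ${}^\kappa\kappa$. Join $(x,y)$ and $(x',y')$ if $x<x'$ and $y>y'$, or conversely. This graph is open. It has no complete subgraph of size $\kappa^+$, since such a subgraph would be a decreasing function.

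Suppose it has a proper colouring with $\kappa$ colours. For each $x$ choose $y_x<z_x$ such that $(x,y_x)$ and $(x,z_x)$ have the same colour. Record this colour and the restrictions of $y_x$ and $z_x$ to $\Delta(y_x,z_x)+1$. Some $x<x'$ have the same record. Then $z_x>y_{x'}$, so $(x,z_x)$ and $(x',y_{x'})$ are adjacent and have the same colour, a contradiction.

(3) Given fewer than $\kappa$ matrices $\mathcal A_j$, we can recursively build a matrix $\mathcal A$ each of whose rows is a concatenation of one row from every $\mathcal A_j$. Then
$$\varnothing\neq\operatorname{Sp}(\mathcal A)\subseteq\bigcap_j\operatorname{Sp}(\mathcal A_j).$$
Also, for every $\xi<\kappa$ there are $\kappa^+$ many $x_\alpha$ which agree below $\xi$, so some $\operatorname{Sp}(\mathcal A)$ is disjoint from $\xi$. Thus the sets $\operatorname{Sp}(\mathcal A)$ generate a proper $\kappa$-complete filter containing the cobounded sets.

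The dual ideal is not $\kappa$-saturated, by hypothesis or, for successor $\kappa$, by Ulam's theorem. Partition $\kappa$ into $\kappa$ positive sets. Each of them meets every $\operatorname{Sp}(\mathcal A)$. So $\operatorname{Syn}(\kappa,\kappa)$ holds, and Lemma 2.2 applies. ∎

## 4. Singular cardinals

Throughout this section $\mu$ and $\kappa$ are as in Theorem A. Note that $\mu^{<\kappa}=\mu$. We prove $\operatorname{Syn}(\mu,\mu)$, which gives Theorem A by Lemma 2.2.

The phrase "for large $i$" means "for all $i$ in a final segment of $\kappa$", and $<^*$ is domination modulo bounded sets. A *scale* is a $<^*$-increasing cofinal sequence in a product.

Here is the plan. Each $x_\alpha$ will code a sequence of small sets $V_{\alpha,i}\subseteq\lambda_i$, for $i<\kappa$. A matrix determines clubs $E_i\subseteq\lambda_i$, and simultaneous splitting occurs where the sets belonging to one row jump together over a point of $E_i$. The main task is to colour the possible jumps so that every colour occurs, whatever the clubs are.

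### 4.1. Choosing the cardinals

Fix $\sigma=\sigma^\kappa$ with $\kappa^+<\sigma<\mu$, such that there are at most $\sigma$ cardinals below $\mu$. Let $\mathfrak a$ be the set of regular cardinals in $(\sigma,\mu)$, so $|\mathfrak a|<\min\mathfrak a$. Every limit cardinal in $(\sigma,\mu)$ has cofinality at most $\sigma$. In particular, all members of $\mathfrak a$ are successors. Let $\mathfrak d\subseteq\mathfrak a$ consist of the successors of regular cardinals.

We use the following standard results of Shelah's pcf theory [Sh-g, AM]. Here $\mathfrak c$ and $\mathfrak e$ are nonempty subsets of $\mathfrak a$.

- **(P1)** For every singular $\nu$, some increasing sequence of $\operatorname{cf}\nu$ regular cardinals cofinal in $\nu$ carries a scale of length $\nu^+$.
- **(P2)** If $\mathfrak c\subseteq\operatorname{pcf}(\mathfrak e)$, then $\operatorname{pcf}(\mathfrak c)\subseteq\operatorname{pcf}(\mathfrak e)$.
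- **(P3)** $\operatorname{cf}(\prod\mathfrak c)=\max\operatorname{pcf}(\mathfrak c)$. Moreover, $\prod\mathfrak c$ is $\lambda$-directed modulo the ideal $J_{<\lambda}[\mathfrak c]$ of subsets whose pcf is contained in $\lambda$.
- **(P4)** There is a generator $\mathfrak b\subseteq\mathfrak a$ for $\mu^+$. That is, $\max\operatorname{pcf}(\mathfrak b)=\mu^+$ and $\mu^+\notin\operatorname{pcf}(\mathfrak a\setminus\mathfrak b)$.

**Lemma 4.1.** Let $U\subseteq\kappa$ be unbounded, and let $\langle\tau_i:i\in U\rangle$ be a strictly increasing sequence in $\mathfrak a$, cofinal in $\mu$. Any $\mu$ functions in $\prod_{i\in U}\tau_i$ have a $<^*$-bound in this product. Moreover:

1. if all $\tau_i$ belong to $\mathfrak b$, the product has a scale of length $\mu^+$;
2. if no $\tau_i$ belongs to $\mathfrak b$, any $\mu^+$ functions in the product have a $<^*$-bound.

*Proof.* To bound $\mu$ functions, at coordinate $i$ bound the first $\tau_i^-$ of them, where $\tau_i^-$ is the cardinal predecessor of $\tau_i$. In case (1), the product has cofinality at most $\mu^+$ by (P3), so we can construct a scale recursively. In case (2), a member of $J_{<\mu^{++}}[\{\tau_i:i\in U\}]$ has $\max\operatorname{pcf}$ below $\mu$ and is therefore bounded. Apply (P3). ∎

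**Lemma 4.2.** If $\sigma\le\pi<\nu\le\mu$ are cardinals and $\nu$ is singular, then $\nu^+\in\operatorname{pcf}(\mathfrak d\cap(\pi,\nu))$.

*Proof.* Use induction on $\nu$. Each regular cardinal in $(\pi^+,\nu)$ either belongs to $\mathfrak d$ or is the successor of a singular cardinal in $(\pi,\nu)$. So all these regular cardinals lie in $\operatorname{pcf}(\mathfrak d\cap(\pi,\nu))$. Apply (P1) and (P2). ∎

Taking $\nu=\mu$, we see that $\mathfrak b\cap\mathfrak d$ is unbounded in $\mu$. By recursion on $i<\kappa$, define cardinals below $\mu$ as follows:

- $\pi_i=\sigma\cdot\prod_{j<i}\mu_j$;
- $\lambda_i=\chi_i^+$ is the **least** member of $\mathfrak b\cap\mathfrak d$ above $\pi_i$;
- $\mu_i=\mu_i^\kappa\ge\lambda_i$, chosen so that $\sup_{i<\kappa}\mu_i=\mu$.

Thus $\chi_i$ is regular and $\pi_i^\kappa=\pi_i\le\chi_i$. The sequences $\langle\chi_i\rangle$ and $\langle\lambda_i\rangle$ are strictly increasing and cofinal in $\mu$. For $i>0$ we have $\chi_i\in\mathfrak a$, and the Cartesian product $\Pi_i=\prod_{j<i}\mu_j$ has size $\pi_i$.

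**Lemma 4.3.** For large $i$, every $\tau\in\mathfrak b\cap\lambda_i$ satisfies one of the following: $\tau\le\pi_i$; or $\pi_i$ is singular and $\tau=\pi_i^+$.

*Proof.* Suppose $\tau_i$ is a counterexample for all $i$ in an unbounded set $U$. By the minimality of $\lambda_i$, we have $\tau_i=\nu_i^+$ with $\nu_i>\pi_i$ singular. The set
$$\mathfrak e=\bigcup_{i<\kappa}\mathfrak d\cap(\pi_i,\lambda_i)$$
is disjoint from $\mathfrak b$. By Lemma 4.2, each $\tau_i$ lies in $\operatorname{pcf}(\mathfrak e)$. Lemma 4.1(1) and (P2) now give $\mu^+\in\operatorname{pcf}(\mathfrak e)$, contrary to (P4). ∎

### 4.2. Small sets with few initial segments

Let $\chi>\aleph_1$ be regular, and take Skolem hulls in $(H(\chi^{++}),\in,\lhd,\chi)$, where $\lhd$ is a well-order. For $0<\eta<\chi^+$ let $e_\eta:\chi\to\eta$ be the $\lhd$-least surjection, and let $e_0=\varnothing$. The set
$$C_\eta=\{\xi<\chi:\operatorname{Sk}(\xi\cup\{\eta\})\cap\chi=\xi\}$$
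is club in $\chi$. Call $(\xi,\eta)$ *admissible* if $\xi\in C_\eta$ and $\operatorname{cf}\xi>\aleph_0$. For such a pair put
$$V(\xi,\eta)=e_\eta[\xi]=\operatorname{Sk}(\xi\cup\{\eta\})\cap\eta.$$
Let $\mathcal V$ be the family of these sets. Each has size less than $\chi$.

**Lemma 4.4.**

1. If $w\in V(\xi,\eta)$, then $(\xi,w)$ is admissible and $V(\xi,\eta)\cap w=V(\xi,w)$.
2. Each $\delta<\chi^+$ has at most $\chi$ subsets belonging to $\mathcal V$.

*Proof.* Put $N=\operatorname{Sk}(\xi\cup\{\eta\})$.

(1) We have $\operatorname{Sk}(\xi\cup\{w\})\subseteq N$, so $\xi\in C_w$. Since $e_w\in N$, we have $N\cap w=e_w[\xi]$.

(2) Let $\delta'$ be the least ordinal with $V(\xi,\eta)\subseteq\delta'$. It suffices to show that $(\xi,\delta')$ leaves at most two possibilities for this set. If $\operatorname{cf}\eta\ne\chi$, then $\delta'=\eta$, which gives one possibility.

If $\operatorname{cf}\eta=\chi$, take a continuous increasing cofinal map $\varphi:\chi\to\eta$ in $N$. Then $\varphi[\xi]$ is a cofinal subset of $N\cap\eta$. So $V(\xi,\eta)$ contains a club of $\delta'$, and $\operatorname{cf}\delta'=\operatorname{cf}\xi>\aleph_0$. Two sets of this second kind with the same $\xi$ and $\delta'$ therefore meet cofinally in $\delta'$. By (1) they are equal. ∎

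We use this construction with $\chi=\chi_i$, writing $\mathcal V_i$ for the family and suppressing $i$ in the other notation. Fix a scale $\langle f_\alpha:\alpha<\mu^+\rangle$ in $\prod_i\lambda_i$. By the first assertion of Lemma 4.1, there are $k_\alpha\in\prod_i\chi_i$ such that for each $\beta<\alpha$,
$$f_\beta(i)\in e_{f_\alpha(i)}[k_\alpha(i)]\quad\text{for large }i.$$

Call $\langle g_\alpha:\alpha<\mu^+\rangle$ *suitable* if $g_\alpha\in\prod_i\chi_i$, $k_\alpha\le^*g_\alpha$, and every pair $(g_\alpha(i),f_\alpha(i))$ is admissible. Given a suitable sequence, put $V_{\alpha,i}=V(g_\alpha(i),f_\alpha(i))$. Then
$$\beta<\alpha\implies f_\beta(i)\in V_{\alpha,i}\quad\text{for large }i.\tag{2}$$

### 4.3. Colouring the gaps

Let $W=\{(i,w):i<\kappa,\ w<\lambda_i\}$. For sets of ordinals $V$ and $E$, call $w\in V$ an *$E$-gap of $V$* if some $\eta\in E$ satisfies
$$\sup(V\cap w)<\eta\le w.$$
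The symbol $\bar E$ always denotes a sequence of clubs $E_i\subseteq\lambda_i$, for $i<\kappa$.

**Proposition 4.5.** There are a suitable sequence and a map $c:W\to\mu$ with the following property. For every $\bar E$ and $\zeta<\mu$ there is $\beta<\mu^+$ such that, for every nonempty $A\subseteq\mu^+\setminus\beta$ of size less than $\kappa$, some $(i,w)\in W$ satisfies:

- **(a)** $c(i,w)=\zeta$, and $w\in V_{\alpha,i}$ for all $\alpha\in A$;
- **(b)** $w$ is an $E_i$-gap of $\bigcup_{\alpha\in A}V_{\alpha,i}$;
- **(c)** either $\chi_i^\kappa=\chi_i$, or $V_{\alpha,i}\cap w$ is the same for all $\alpha\in A$.

*Proof.* There are two cases.

**Case 1: $U=\{i:\chi_i\in\mathfrak b\}$ is unbounded.**

By Lemma 4.3, after removing an initial segment of $U$ we have $\chi_i\in\{\pi_i,\pi_i^+\}$ for $i\in U$. Hence $\chi_i^\kappa=\chi_i$ for $i\in U$, which will give (c).

Choose a suitable sequence such that $g_\alpha\restriction U$ dominates the $\alpha$-th member of a fixed scale in $\prod_{i\in U}\chi_i$. Choose $c$ so that, for each $i$, the map $c(i,\cdot)$ takes every value $\zeta<\lambda_i$ on a stationary set of ordinals of cofinality $\chi_i$.

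Let $\bar E$ and $\zeta$ be given. For large $i\in U$ pick $w_i\in E_i$ with $\operatorname{cf}w_i=\chi_i$ and $c(i,w_i)=\zeta$. There are $\gamma<\mu^+$ and $l\in\prod_{i\in U}\chi_i$ such that $w_i=e_{f_\gamma(i)}(l(i))$ for large $i\in U$. Choose $\beta>\gamma$ such that $l<^*g_\alpha\restriction U$ for all $\alpha\ge\beta$. For such $\alpha$, (2) and Lemma 4.4(1) give
$$w_i\in V(g_\alpha(i),f_\gamma(i))\subseteq V_{\alpha,i}\quad\text{for large }i\in U.$$
If $A\subseteq\mu^+\setminus\beta$ and $|A|<\kappa$, one $i\in U$ works for all $\alpha\in A$. This gives (a). The set $\bigcup_{\alpha\in A}V_{\alpha,i}$ has size less than $\chi_i=\operatorname{cf}w_i$, and $w_i\in E_i$. This gives (b).

**Case 2: $\chi_i\notin\mathfrak b$ for large $i$.**

Now any $\mu^+$ functions in $\prod_i\chi_i$ have a $<^*$-bound.

*Step 1: making the sets cohere.* Build a pointwise strictly increasing sequence $\langle g^\varepsilon:\varepsilon<\kappa^+\rangle$ in $\prod_i\chi_i$. Let $g^0$ bound all the $k_\alpha$, and let $g^{\varepsilon+1}$ bound all the functions
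$$i\mapsto\min(C_{f_\alpha(i)}\setminus g^\varepsilon(i))\qquad(\alpha<\mu^+),$$
in both cases modulo bounded sets. Let $g$ be the pointwise supremum. Since $\kappa^+<\chi_i$, we have $g(i)<\chi_i$ and $\operatorname{cf}g(i)=\kappa^+$.

Fix $\alpha$. For $\kappa^+$ many $\varepsilon$, the displayed function lies below $g^{\varepsilon+1}$ on one and the same final segment of $\kappa$. On that segment $g(i)\in C_{f_\alpha(i)}$. We can therefore choose a suitable sequence with $g_\alpha(i)=g(i)$ for large $i$. By (2) and Lemma 4.4(1),
$$\beta<\alpha\implies V_{\beta,i}=V_{\alpha,i}\cap f_\beta(i)\subsetneq V_{\alpha,i}\quad\text{for large }i.\tag{3}$$

For $w<\lambda_i$ put $\operatorname{ht}_i(w)=\operatorname{otp}(e_w[g(i)])$. This function does not depend on $\alpha$. For each $\alpha$ and large $i$,
$$\operatorname{ht}_i(w)=\operatorname{otp}(V_{\alpha,i}\cap w)\qquad\text{for all }w\in V_{\alpha,i}.\tag{4}$$

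*Step 2: the exact upper bound of the heights.* Put $h_\alpha(i)=\operatorname{otp}V_{\alpha,i}<\chi_i$. By (3), the $h_\alpha$ are $<^*$-increasing. Since $2^\kappa<\mu^+$, they have an exact upper bound $h$ (see [J, Chapter 24]). Thus $h_\alpha<^*h$ for all $\alpha$, and:

> **(E)** If $U\subseteq\kappa$ is unbounded and $b(i)<h(i)$ for $i\in U$, then for some $\alpha$ we have $b(i)<h_\alpha(i)$ for large $i\in U$.

The $h_\alpha$ have a bound in $\prod_i\chi_i$, so (E) implies that $h(i)<\chi_i$ for large $i$. Put $\tau_i=\operatorname{cf}h(i)$.

The $\tau_i$ tend to $\mu$. Otherwise $\tau_i\le\nu<\mu$ on an unbounded set $U$, on which we may assume $h(i)>0$. Then $\prod_{i\in U}h(i)$ has a cofinal subset of size at most $\nu^\kappa<\mu$. By (E), a single $h_\alpha$ strictly dominates this subset on $U$. This is impossible, as $h_\alpha<^*h$.

Also $\tau_i\in\mathfrak b$ for large $i$. Otherwise there is an unbounded $U$ on which the $\tau_i$ are strictly increasing members of $\mathfrak a\setminus\mathfrak b$. Apply Lemma 4.1(2) to cofinal subsets of the $h(i)$ of order type $\tau_i$. This gives $b\in\prod_{i\in U}h(i)$ bounding every $h_\alpha\restriction U$, contrary to (E).

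By Lemma 4.3, we can fix $i_0>0$ such that for $i\ge i_0$ the cardinal $\tau_i$ is infinite and
$$\tau_i\le\pi_i,\quad\text{or}\quad\pi_i\text{ is singular and }\tau_i=\pi_i^+.$$

*Step 3: coding heights by earlier coordinates.* For each $i\ge i_0$ there are $z_i(\eta,\xi)\in\Pi_i$, for $\eta<h(i)$ and $\xi<\sigma$, with the following property.

> **(Z)** If $Y\subseteq\Pi_i$ and $|Y|<\min(\tau_i,\pi_i)$, then $\{\eta<h(i):z_i(\eta,\xi)\in Y\text{ for all }\xi<\sigma\}$ is bounded in $h(i)$.

There is a map $h(i)\to\tau_i$ under which bounded sets have bounded preimages, so it suffices to arrange this with $\tau_i$ in place of $h(i)$. Identify $\Pi_i$ with $\pi_i$. If $\tau_i\le\pi_i$, take $z_i(\eta,\xi)=\eta$.

Otherwise $\tau_i=\pi_i^+$ and $\operatorname{cf}\pi_i\le\sigma$. Fix a scale for $\pi_i$ by (P1), and let $z_i(\eta,\cdot)$ enumerate the range of its $\eta$-th member. If $|Y|<\pi_i$, then $\sup(Y\cap\nu)<\nu$ for all sufficiently large regular $\nu<\pi_i$. All sufficiently late members of the scale eventually exceed these suprema, so their ranges are not contained in $Y$. This proves (Z).

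*Step 4: splitting an ideal.* Put
$$G(\alpha,\bar E)=\{(i,w):w\text{ is an }E_i\text{-gap of }V_{\alpha,i}\}.$$
Call a subset of $W$ *bounded* if its first coordinates are bounded in $\kappa$. Call $P\subseteq W$ *null* if there is $\bar E$ such that $P\cap G(\alpha,\bar E)$ is bounded for every $\alpha$. Otherwise call $P$ *positive*.

Any $\mu$ null sets have a common witness. Indeed, given witnesses $\bar E^\zeta$ for $\zeta<\mu$, take $E_i=\bigcap_{\zeta<\chi_i}E_i^\zeta$.

**Lemma 4.6.** If $S\subseteq\kappa\setminus i_0$ is stationary and $\theta<\mu$, then $W_S=\{(i,w)\in W:i\in S\}$ has $\theta$ pairwise disjoint positive subsets.

*Proof.* Suppose not. Increasing $\theta$, we may assume that $\sigma\le\theta=\theta^\kappa<\mu$. For $j<\kappa$ and $q\in{}^\kappa\sigma$ define
$$F_{j,q}(i,w)=z_i\big(\operatorname{ht}_i(w),q(i)\big)(j)\in\mu_j$$
on those $(i,w)\in W_S$ with $j<i$ and $\operatorname{ht}_i(w)<h(i)$.

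For each $(j,q)$ choose a maximal family of pairwise disjoint sets $y\in[\mu_j]^{\le\kappa}$ for which $F_{j,q}^{-1}[y]$ is positive. Each family has size less than $\theta$. Let $K$ be the union of all members of all these families. As $\sigma^\kappa=\sigma$, we have $|K|\le\theta$. By maximality, all the sets
$$F_{j,q}^{-1}[y]\qquad\big(j<\kappa,\ q\in{}^\kappa\sigma,\ y\in[\mu_j\setminus K]^{\le\kappa}\big)\tag{5}$$
are null. There are at most $\mu$ of them, so we can fix a common witness $\bar E$.

The set $Y_i=\Pi_i\cap{}^iK$ has size at most $\theta$, and $\theta<\min(\tau_i,\pi_i)$ for large $i$. For these $i$, let $b(i)<h(i)$ bound the set in (Z) for $Y=Y_i$. By (E), choose $\beta$ with $b<^*h_\beta$.

Pick $\eta_i\in E_i$ above $f_\beta(i)$ with $\operatorname{cf}\eta_i=\chi_i$. Choose $\gamma$ such that $\eta_i<f_\gamma(i)$ for large $i$, and let $\alpha>\beta,\gamma$. By (2),
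$$w_i=\min(V_{\alpha,i}\setminus\eta_i)$$
exists for large $i$. It is an $E_i$-gap of $V_{\alpha,i}$, because $|V_{\alpha,i}|<\operatorname{cf}\eta_i$. By (3) and (4), for large $i$,
$$b(i)<h_\beta(i)\le\operatorname{ht}_i(w_i)<h_\alpha(i)<h(i).$$
By the choice of $b(i)$, there are $q(i)<\sigma$ and $j(i)<i$ with
$$z_i\big(\operatorname{ht}_i(w_i),q(i)\big)(j(i))\notin K.$$

Extend $q$ arbitrarily to $\kappa$. By Fodor's lemma, $j(i)$ has a constant value $j$ on a stationary $S'\subseteq S$. Put $y=\{F_{j,q}(i,w_i):i\in S'\}$. Then $F_{j,q}^{-1}[y]$ is one of the sets (5), and its intersection with $G(\alpha,\bar E)$ is unbounded. This contradicts the choice of $\bar E$. ∎

We can now finish Case 2. Partition $\kappa\setminus i_0$ into stationary sets $S_j$ for $j<\kappa$, and apply Lemma 4.6 to $S_j$ and $\mu_j$. This gives pairwise disjoint positive sets $P_\zeta$ for $\zeta<\mu$. Let $c$ take the value $\zeta$ on $P_\zeta$, and be arbitrary elsewhere.

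Given $\bar E$ and $\zeta$, choose $\beta$ such that $P_\zeta\cap G(\beta,\bar E)$ is unbounded. Let $A\subseteq\mu^+\setminus\beta$ be nonempty and of size less than $\kappa$. By (3), for large $i$ the set $V_{\beta,i}$ is an initial segment of $V_{\alpha,i}$ for every $\alpha\in A$. Any $(i,w)\in P_\zeta\cap G(\beta,\bar E)$ with $i$ this large satisfies (a), (b) and (c). This proves Proposition 4.5. ∎

### 4.4. Gaps give simultaneous splitting

**Theorem 4.7.** $\operatorname{Syn}(\mu,\mu)$ holds.

*Proof.* Take $V_{\alpha,i}$ and $c$ from Proposition 4.5. In the lexicographic order, $W$ has order type $\mu$, and we identify it with $\mu$. Let $L=\{0,1\}$, and define
$$x_\alpha(i,w)=1\iff w\in V_{\alpha,i}.$$
The $x_\alpha$ are distinct by (2), since $f_\beta(i)\notin V_{\beta,i}$. The restriction of $x_\alpha$ below $(i,w)$ is determined by $w$ and $\langle V_{\alpha,j}:j\le i\rangle$. As $|\mathcal V_j|\le\lambda_j\le\mu_j$, the tree $T$ has size at most $\mu$.

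Let $\mathcal A$ be a matrix with rows of length $\rho$, and let $\zeta<\mu$. An *$i$-configuration* is a pair $(P,R)$, where:

- $P=\langle P_{\varepsilon,j}:\varepsilon<\rho,\ j<i\rangle$ with $P_{\varepsilon,j}\in\mathcal V_j$;
- $R=\langle R_\varepsilon:\varepsilon<\rho\rangle$ with $R_\varepsilon\in\mathcal V_i$, and $R$ is required to be constant if $\chi_i^\kappa\ne\chi_i$.

There are at most $\pi_i^\kappa\le\chi_i$ possibilities for $P$. By Lemma 4.4(2), for each $\delta<\lambda_i$ at most $\chi_i$ many $i$-configurations satisfy $\bigcup_\varepsilon R_\varepsilon\subseteq\delta$.

Let $Z(P,R)$ be the set of $w<\lambda_i$ for which some $a\in\mathcal A$ satisfies, for all $\varepsilon<\rho$ and $j<i$,
$$V_{a(\varepsilon),j}=P_{\varepsilon,j},$$
and, for all $\varepsilon<\rho$,
$$w\in V_{a(\varepsilon),i}\quad\text{and}\quad V_{a(\varepsilon),i}\cap w=R_\varepsilon.$$
By the preceding count, there is a club $E_i\subseteq\lambda_i$ such that for every $\eta\in E_i$ and every $i$-configuration $(P,R)$:
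$$\text{if }\sup\bigcup_\varepsilon R_\varepsilon<\eta\text{ and }Z(P,R)\text{ is bounded in }\lambda_i,\text{ then }Z(P,R)\subseteq\eta.\tag{6}$$

Apply Proposition 4.5 to $\bar E$ and $\zeta$, obtaining $\beta$. Choose a row $a\in\mathcal A$ all of whose entries are at least $\beta$. Let $(i,w)$ be given by the proposition for $A=\operatorname{ran}a$. Put
$$P_{\varepsilon,j}=V_{a(\varepsilon),j},\qquad R_\varepsilon=V_{a(\varepsilon),i}\cap w.$$
By (a), (c) and Lemma 4.4(1), this is an $i$-configuration, and $w\in Z(P,R)$. By (b) and (6), $Z(P,R)$ is unbounded in $\lambda_i$.

Choose $w'\in Z(P,R)$ above $w$, witnessed by a row $b$. For every $\varepsilon<\rho$ we have $V_{b(\varepsilon),i}\cap w'=R_\varepsilon\subseteq w$. So $x_{a(\varepsilon)}$ and $x_{b(\varepsilon)}$ agree below $(i,w)$, while
$$x_{b(\varepsilon)}(i,w)=0<1=x_{a(\varepsilon)}(i,w).$$
Thus $(i,w)\in\operatorname{Sp}(\mathcal A)$, and its colour is $\zeta$. ∎

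This completes the proof of Theorem A.

## 5. Proof of Theorem B

Let $\kappa=\theta^+$, and let $\nu=\nu^\kappa$ be an arbitrarily large infinite cardinal. We use Shelah's theorem [Sh-b, Chapter XIII] that for every limit ordinal $\delta$,
$$\aleph_\delta^{\operatorname{cf}\delta}<\aleph_{(|\delta|^{\operatorname{cf}\delta})^+}.$$
By the usual computation of cardinal powers [J, Chapter 5], $\aleph_\gamma^\kappa$ equals $2^\kappa$, or $\aleph_\gamma$, or $\aleph_\delta^{\operatorname{cf}\delta}$ for some limit $\delta\le\gamma$ with $\operatorname{cf}\delta\le\kappa$. Hence
$$\gamma<\nu^+\implies\aleph_\gamma^\kappa<\aleph_{\nu^+}.$$
So club many $\delta<\nu^+$ satisfy $\aleph_\gamma^\kappa<\aleph_\delta$ for all $\gamma<\delta$. Choose such a $\delta>\nu$ of cofinality $\kappa$, and put $\mu=\aleph_\delta$. Then $\delta<\nu^+\le\mu$, so $\mu$ is singular and $\mu<\aleph_\mu$.

Thus $\mu$ satisfies the hypotheses of Theorem A, and $\mu^\theta=\mu$. Theorem 4.7 and Lemma 2.2 give both conclusions, since $|\operatorname{inc}(B)^\theta/D|\le\mu^\theta=\mu$. ∎

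Two natural questions remain. Does ZFC give an entangled order of size $\aleph_{\omega+1}$? Our Lemma 4.6 uses Fodor's lemma and so needs uncountable cofinality. Does Theorem C(3) hold for every uncountable $\kappa=\kappa^{<\kappa}$, including measurable $\kappa$?
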